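\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{Bulk Universality for Sparse non-Hermitian Random Matrices\\ of Every Supercritical Mean Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

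\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an $N\times N$ matrix with i.i.d.\ entries that are nonzero with probability $d/N$. For every fixed $d>1$ we prove that the local eigenvalue process around a typical point of the nonzero spectrum converges to the infinite Ginibre process. The nonzero entries may have any real or complex law of finite variance, so the adjacency matrix of the Erd\H{o}s--R\'enyi digraph is included. The result holds throughout the punctured spectral disk, and the condition $d>1$ is optimal. The main ingredient is a local law in which the spectral parameter is a $2\times2$ Jordan block. It shows that the eigenvalue density is conserved from the global scale down to the microscopic one.
\end{abstract}

\section{Introduction}
The subject of this paper is the microscopic distribution of the eigenvalues of a non-Hermitian random matrix with a bounded expected number of nonzero entries in each row.
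\begin{definition}\label{def1}
Let $d>1$, and let $x$ be a complex random variable with $\P(x=0)=0$ and $\E|x|^2<\infty$. We write $X\in\mc S_N(d,x)$ if $X_{ij}=\xi_{ij}x_{ij}$ for $i,j\in[N]$, where the $\xi_{ij}$ are Bernoulli variables of mean $d/N$, the $x_{ij}$ are copies of $x$, and all of them are independent.
\end{definition}

The first example is $x=1$, for which $X$ is the adjacency matrix of a directed Erd\H os--R\'enyi graph. Sah--Sahasrabudhe--Sawhney \cite{SSS} proved that its empirical spectral measure converges. The limit is not the circular law, which holds when $d\to\infty$ (Rudelson--Tikhomirov \cite{RT}). See \cite{CZ} for the spectral edge, and \cite{Peron} for numerical evidence of Ginibre statistics in directed networks.

The second example is a variable with $\E x=\E x^2=0$ and all moments finite. If $d$ is replaced by $N^\epsilon$, this is the basic case of the main theorem of Osman \cite{Osman}, which states that the bulk correlation functions converge to those of the complex Ginibre ensemble. For dense matrices this was proved by Tao--Vu \cite{TV} under four matching moments and by Maltsev--Osman \cite{MO} without them. The corresponding results at the edge are in \cite{CES,He}.

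The proof in \cite{Osman} adds a Gaussian component and removes it by a cumulant expansion in inverse powers of the degree. At fixed $d$ there is no such expansion, and the diagonal resolvent entries remain random in the limit. In the Hermitian setting, bulk universality is known for regular graphs of fixed degree \cite{HHW,OpenAI}, and for Erd\H os--R\'enyi graphs of diverging degree after averaging over the energy \cite{BCHHK}. Our purpose is to extend non-Hermitian bulk universality from $d=N^\epsilon$ to every constant $d>1$.

The local density is determined by the cavity equation, which in this setting goes back to \cite{RP}; see also \cite{MNR}. Write $w=|x|^2$, and set
\begin{align}
r_c:=\min_{0<\alpha\le1}(d\,\E w^\alpha)^{1/\alpha},\qquad \mbb B:=\{z\in\mbb C:0<|z|^2<r_c\}.
\end{align}
If $|x|=1$, then $r_c=d$. The equation, for a random variable $h$ with values in $[0,\infty)$, is
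\begin{align}
h\overset{\rm law}{=}\frac{B}{r+AB},\qquad A,B\text{ independent copies of }\sum_{l=1}^{{\rm Poi}(d)}w_lh_l,\label{eq:RDE}
\end{align}
where $w_l,h_l$ are independent copies of $w,h$. We will see in Lemma \ref{lem:tree} that for $0<r<r_c$ it has exactly one solution $h_*$ other than zero. Moreover, $F(r):=\E[r/(r+AB)]$ is locally Lipschitz on $(0,r_c)$, and
\begin{align}
\sigma(z):=F'(|z|^2)
\end{align}
is locally bounded away from zero on $\mbb B$. Let ${\rm Gin}$ be the determinantal point process with kernel $\pi^{-1}\exp(\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2)$. Our main result is the following.

\begin{theorem}\label{thm1}
Let $d>1$ and let $X\in\mc S_N(d,x)$ have eigenvalues $\lambda_i$. For every nonnegative $f\in C_c(\mbb C)$,
\begin{align}
\lim_{N\to\infty}\int_{\mbb B}\Bigl|\E\exp\Bigl\{-\sum_if\bigl(\sqrt{N\sigma(z)}\,(\lambda_i-z)\bigr)\Bigr\}-\E\exp\Bigl\{-\sum_{\zeta\in{\rm Gin}}f(\zeta)\Bigr\}\Bigr|\diff^2z=0.\label{eq:main}
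\end{align}
Moreover, $N^{-1}\E\sum_ig(\lambda_i)\to\pi^{-1}\int_{\mbb B}g\sigma\diff^2z$ for every $g\in C_c(\mbb C\setminus\{0\})$.
\end{theorem}

Thus the law of the rescaled eigenvalue process converges to that of ${\rm Gin}$, in measure with respect to $z$. By the last assertion, $\mbb B$ carries all of the limiting spectrum away from the origin. The range of $d$ is optimal: for $d\le1$ only $o(N)$ vertices lie on directed cycles, so all but $o(N)$ eigenvalues vanish.

The mode of convergence is weaker than in \cite{Osman}. We obtain neither a rate nor convergence of correlation functions, and we do not treat a prescribed $z$. Some points do have to be excluded. For $x=1$, isolated cycles make each root of unity an eigenvalue with probability bounded away from zero.

We deduce Theorem \ref{thm1} from a result on random perturbations of deterministic matrices. The noise is the $L\times L$ \emph{spherical} matrix $S=G_0^{-1}G_1$, where $G_0,G_1$ have independent standard complex Gaussian entries.

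\begin{definition}\label{def2}
Let $\eta>0$, let $\Gamma(\zeta)$ be an $L\times L$ matrix of rational functions, and let $\mf p$ be a polynomial with $\mf p(0)\ne0$ whose product with every minor of $\Gamma$ is a polynomial. Put
\[
\ell:=\log\bigl(|\mf p|^2\det(\eta^2+\Gamma^*\Gamma)\bigr),\qquad
\Theta_1:=\eta(\eta^2+\Gamma\Gamma^*)^{-1/2}\,\Gamma'\,(\eta^2+\Gamma^*\Gamma)^{-1/2}\big|_{\zeta=0}.
\]
We write $(\mf p,\Gamma,\eta)\in\mc F_L(\sigma,\delta)$ if
\begin{enumerate}[label=(\alph*)]
\item $|\|\Theta_1\|_2^2-\sigma|\le\delta$;
\item $\|\Theta_1\|\le\delta$;
\item the measure $\frac14\Delta\ell-\sigma\diff^2\zeta$ has total variation at most $\delta$ on $\{|\zeta|\le1/\delta\}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm2}
Fix $\sigma>0$. Let $L\to\infty$ and $(\mf p,\Gamma,\eta)\in\mc F_L(\sigma,\delta_L)$, where $\delta_L\to0$. Then the zeros of $\mf p(\zeta)\det(\Gamma(\zeta)+\eta S)$ converge in distribution to $\sigma^{-1/2}{\rm Gin}$.
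\end{theorem}

We apply this to a Schur complement. Fix $\vartheta\in\{0,1\}$ and $\gamma\in(0,1/2]$. For a large integer $L$, set
\[
D:=\lceil\log^2L\rceil,\qquad T:=L^\gamma,\qquad\eta:=T/L.
\]
Let $U,V\in\mbb C^{N\times L}$ be independent of $X$, with independent columns distributed as $\sum_{l\le D}x_l\mbf e_{j_l}$, where the $j_l$ are independent and uniform in $[N]$. With $z_\zeta:=z+N^{-1/2}\zeta$, define
\begin{align}
M(z):=\begin{pmatrix}X-z&U\\V^T&-\vartheta z\end{pmatrix},\quad \mf p(\zeta):=\det(X-z_\zeta),\quad\Gamma(\zeta):=-\vartheta z_\zeta-V^T(X-z_\zeta)^{-1}U.\label{eq:ports}
\end{align}
We call the first $N$ indices of $M$ \emph{vertices} and the last $L$ \emph{ports}.

\begin{theorem}\label{thm3}
Let $z$ be uniform on a compact annulus $\mbb K\subset\mbb B$ and independent of $X,U,V$. There are $c,C>0$ and $\delta_L\to0$ such that, for large $L$ and $N\ge N_0(L)$:
\begin{enumerate}[label=(\alph*)]
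\item $(\mf p,\Gamma,\eta)\in\mc F_L(\sigma(z),\delta_L)$ with probability at least $1-\delta_L$;
\item with probability at least $1-L^{-c}$, all diagonal entries of $\eta(\eta^2+\Gamma\Gamma^*)^{-1}$ and $\eta(\eta^2+\Gamma^*\Gamma)^{-1}$ at $\zeta=0$ are at most $C$.
\end{enumerate}
\end{theorem}

To prove (a), we replace $z$ by a Jordan block and regularise the Hermitisation at $k$ random vertices. The resulting $2\times2$ cavity equation is rigid: its nondegenerate solutions are $(h_*Q,h_*Q^{-1})$ with a constant matrix $Q$. This forces a truncated version of the density to stay almost constant as $k$ decreases from a small multiple of $N$ to a constant. Jensen's formula then shows that nothing was lost in the truncation. Part (b) is the reason for introducing ports. The diagonal resolvent entries at vertices may have heavy tails, whereas those at ports are bounded.

It remains to produce the noise $\eta S$ within the sparse model. Attaching a fixed forest to the graph changes the law of the nonzero spectrum by $o(1)$, and by (b) a suitable forest imitates $\eta S$. The insertion of vertices of large degree at a vanishing cost in total variation is used in \cite{SSS}. Restricting the resolvent to sampled vertices, and replacing a Gaussian vector by a sum over sampled vertices, are used in \cite{BCHHK}.

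Sections \ref{sec2}, \ref{sec3} and \ref{sec4} prove Theorems \ref{thm2}, \ref{thm3} and \ref{thm1} respectively. The analysis of the cavity equation is carried out in the appendices.

\paragraph{Notation} The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$, and $e_p(A)$ is the $p$-th elementary symmetric function of the eigenvalues of $A$. We write $r=|z|^2$. The number $q\in(0,1)$ solves $q=e^{-d(1-q)}$; recall that $dq<1$. Positive constants $c,C$ may change from line to line and depend on $d,x,\gamma,\mbb K$, and $a\simeq b$ means $cb\le a\le Cb$. In Sections \ref{sec3} and \ref{sec4}, $o(1)$ refers to the limit $N\to\infty$ followed by $L\to\infty$. By Mecke's formula we mean the identity $\E\sum_{a\in\mc P}g(a,\mc P)=\int\E g(a,\mc P+\delta_a)\,m(\mathrm da)$ for a Poisson process $\mc P$ of intensity $m$.

\section{Proof of Theorem \ref{thm2}}\label{sec2}
Write $S=O\Sigma\wt O^*$, where $\Sigma=\diag(\varsigma_1\ge\dots\ge\varsigma_L)$ and the Haar unitaries $O,\wt O$ are independent. Let $\Sigma_n$ retain only the first $n$ entries of $\Sigma$. Put $v_p:=\binom Lp^{-2}e_p(\Sigma^2)$, and define $v_p^{(n)}$ in the same way from $\Sigma_n$.

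For deterministic matrices $A,B,E_1,E_2$, the Cauchy--Binet formula and Schur orthogonality give
\begin{align}
&\E\bigl|\det(A+OE_1\wt O^*B)-\det(A+OE_2\wt O^*B)\bigr|^2\nonumber\\
&\qquad=\sum_p\binom Lp^{-2}\|\wedge^pE_1-\wedge^pE_2\|_2^2\;[t^p]\det(A^*A+tB^*B).\label{eq:L2}
\end{align}
The same holds with both terms involving $E_2$ omitted.

\begin{lemma}\label{lem:spherical}
There is a function $\ms C$ of $\Sigma$, tight as $L\to\infty$, such that $v_p\le\ms Cp^6$ and $v_p-v_p^{(n)}\le\ms Cp^{10}/n$ for all $p,n\ge1$.
\end{lemma}
\begin{proof}
Let $g$ be a further Gaussian vector, $W=G_0G_0^*+gg^*$, and $v_p'=\binom Lp^{-2}e_p(G_1^*W^{-1}G_1)$. The inverse of a principal $p\times p$ block of $W^{-1}$ is Wishart with $p+1$ degrees of freedom, so the determinant of that block has mean $1/p!$. Hence
\[
\E v'_p=\binom Lp^{-2}\frac{L!}{(L-p)!}\binom Lp\frac1{p!}=1,
\]
and $\sup_pv_p'/(p+1)^2$ is tight. Also $\varsigma_1/L\le\|G_0^{-1}\|\|G_1\|/L$ is tight. Interlacing and $\binom L{p-1}\le p^2L^{-1}\binom Lp$ give $v_p\le v_p'+(\varsigma_1/L)^2p^4v'_{p-1}$, which is the first bound. It implies $\varsigma_p\le v_p^{1/2p}eL/p$. The second bound now follows from $v_p-v_p^{(n)}\le p^4v_{p-1}L^{-2}\sum_{l>n}\varsigma_l^2$.
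\end{proof}

Let $\mc V(\zeta)\subset\mbb C^{2L}$ be the column space of $\binom{\Gamma(\zeta)}{\eta}$, and let $\Xi(\zeta)$ be $\mf p(\zeta)$ times the exterior product of these columns. Then $\Xi$ is a polynomial and $|\Xi|^2=e^\ell$. Let $\mf n(\zeta)$ be the component of $\Xi(\zeta)$ along the unit vector $\Xi(0)/|\Xi(0)|$. Where $\mf n\neq0$, the space $\mc V(\zeta)$ is the graph of a holomorphic map $\Theta(\zeta):\mc V(0)\to\mc V(0)^\perp$, and
\[
e^\ell=|\mf n|^2\det(1+\Theta^*\Theta).
\]
We have $\Theta(0)=0$. In the orthonormal frames obtained by normalising $\binom\Gamma\eta$ and $\binom{\eta}{-\Gamma^*}$ at $0$, we have $\Theta'(0)=\Theta_1$.

\begin{lemma}\label{lem:chart}
Under the assumptions of Theorem \ref{thm2}, $\mf n$ has no zeros in any fixed disk for large $L$. Locally uniformly, $e^\ell/|\mf n|^2\to e^{\sigma|\zeta|^2}$ and $\|\Theta(\zeta)-\zeta\Theta_1\|_2\to0$.
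\end{lemma}
\begin{proof}
We use polarisation, as in Calabi's rigidity theorem \cite{Calabi}. On $|\zeta|<R$ write $\ell=\sigma|\zeta|^2+2\,{\rm Re}\,g+\psi$, where $g$ is holomorphic and $\psi$ is the Green potential of $\Delta\ell-4\sigma$. Then $\psi\le\sigma R^2$ because $\Delta\ell\ge0$, and $\psi\to0$ in $L^1$ by (c).

The Gram kernel of $e^{-g}\Xi$ is therefore bounded. It is holomorphic in $(\zeta,\bar\zeta')$, and on the diagonal it converges in measure to $e^{\sigma|\zeta|^2}$. By Montel's theorem it converges locally uniformly to $e^{\sigma\zeta\bar\zeta'}$. This proves the first two claims.

The Taylor series of $\wedge^p\Theta(\zeta)$ starts with $\zeta^p\wedge^p\Theta_1$. Averaging $\det(1+\Theta^*\Theta)=\sum_p\|\wedge^p\Theta\|_2^2$ over $|\zeta|=\rho$, we find
\[
e^{\sigma\rho^2}+o(1)\ge\det(1+\rho^2\Theta_1^*\Theta_1)+\frac1{2\pi}\int_0^{2\pi}\|\Theta(\rho e^{i\theta})-\rho e^{i\theta}\Theta_1\|_2^2\diff\theta .
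\]
By (a) and (b) the determinant on the right tends to $e^{\sigma\rho^2}$, which gives the last claim.
\end{proof}

For an $L\times L$ matrix $W$, put
\begin{align}
f_W(\zeta):=\mf p(\zeta)\det(\Gamma(\zeta)+\eta W)/\mf n(\zeta).\label{eq:fW}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $(G_0',G_1')$ be the Gaussian matrix $(G_0,G_1)$ written in the frames of $\mc V(0)$ and $\mc V(0)^\perp$. Up to a constant phase,
\begin{align}
f_S(\zeta)=\frac{\det G_0'}{\det G_0}\det(1+S'\Theta(\zeta)),\qquad S':=G_0'^{-1}G_1'.\label{eq:rotate}
\end{align}
So we study $\det(1+S\Theta(\zeta))$. By \eqref{eq:L2}, Lemma \ref{lem:spherical} and $e_p(\Theta^*\Theta)\le\|\Theta\|_2^{2p}/p!$, these random holomorphic functions are tight. Replacing $\Sigma$ by $\Sigma_n$ changes them by $O(\ms C/n)$ in conditional mean square.

After this replacement they depend only on $\Sigma_n/L$ and the upper left $n\times n$ block of $L\wt O^*\Theta(\zeta)O$. For fixed $n$, this block converges to $\sigma^{1/2}\zeta$ times a standard Gaussian matrix. Indeed, by Lemma \ref{lem:chart} we may replace $\Theta(\zeta)$ by $\zeta\Theta_1$. We may also replace the first $n$ columns of $\sqrt LO,\sqrt L\wt O$ by Gaussian matrices $Y,\wt Y$. Given $Y$, the rows of $\wt Y^*\Theta_1Y$ are independent Gaussian vectors with covariance $Y^*\Theta_1^*\Theta_1Y$, and this tends to $\sigma1_n$ by (a) and (b).

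Hence the subsequential limits are the same as for $\Theta(\zeta)=(\sigma/L)^{1/2}\zeta1_L$. They equal $1$ at the origin, so by Hurwitz's theorem the zero processes also have the same limits. By Krishnapur's theorem \cite{Krishnapur}, the zeros of $\det(G_0+\lambda G_1)$ are determinantal with kernel
\[
\frac L\pi\,\frac{(1+\lambda\bar\lambda')^{L-1}}{[(1+|\lambda|^2)(1+|\lambda'|^2)]^{(L+1)/2}}.
\]
In the variable $\sqrt L\lambda$ this kernel converges locally uniformly to that of ${\rm Gin}$.
\end{proof}

We record two consequences of \eqref{eq:rotate}. The functions $f_S/f_S(0)$ are tight. Also, two subspaces of equal dimension can be exchanged by a unitary, so
\begin{align}
|f_S(0)|\overset{\rm law}=|f_S(0)|^{-1}.\label{eq:symmetry}
\end{align}

\section{Local Law for the Doubled Matrix}\label{sec3}
Throughout this section we exclude the countably many $z$ that are, with positive probability, an eigenvalue of a principal submatrix of some $X$. For $s\ge0$, let $\mbf M$ be the matrix with $2\times2$ entries obtained from $M(z)$ by replacing $z$ with
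\[
Z:=\begin{pmatrix}z&\sqrt s\\0&z\end{pmatrix}.
\]
Let $\Lambda,\wt\Lambda\geq0$ be diagonal matrices, called \emph{fields}, that equal $\eta$ at the ports. Define
\begin{align}
\mbf G:=\begin{pmatrix}\Lambda&\mbf M\\-\mbf M^*&\wt\Lambda\end{pmatrix}^{-1}=\begin{pmatrix}\mbf P&-\mbf R^*\\\mbf R&\wt{\mbf P}\end{pmatrix},\qquad h_i:=\mbf P_{ii},\quad\wt h_i:=\wt{\mbf P}_{ii}.
\end{align}
The inverse exists because a null vector must vanish at the ports and $X-z$ is invertible. For positive fields, $\mbf P=(\Lambda+\mbf M\wt\Lambda^{-1}\mbf M^*)^{-1}$ and $\wt{\mbf P}=(\wt\Lambda+\mbf M^*\Lambda^{-1}\mbf M)^{-1}$. With $\mbf\Lambda=\Lambda\oplus\wt\Lambda$, the Ward identity reads
\begin{align}
\mbf G\mbf\Lambda\mbf G^*=\mbf G^*\mbf\Lambda\mbf G=\mbf P\oplus\wt{\mbf P}.\label{eq:ward}
\end{align}

Let $G,P,\wt P,R$ be the same objects for $M$ in place of $\mbf M$. Let $J=1_N\oplus\vartheta1_L$, let $\tau_l\ge0$ be the eigenvalues of $JPJ\wt P$, and set
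\[
\Psi(s):=\sum_l\log(1+s\tau_l),\qquad u(s):=s\Psi'(s).
\]
Differentiation gives $\sum_l\tau_l=\frac14\Delta_z\log\det G^{-1}$. Since $\det G^{-1}$ is a sum of squared moduli of polynomials of degree at most $N+L$,
\begin{align}
\int\sum_l\tau_l\diff^2z\le\pi(N+L).\label{eq:area}
\end{align}

\begin{lemma}\label{lem:identities}
The following hold, together with their analogues for $\wt h$.
\begin{enumerate}[label=(\roman*)]
\item $\log\det\mbf G^{-1}=2\log\det G^{-1}+\Psi(s)$.
\item $\sum_i(\Lambda_ih_i-\wt\Lambda_i\wt h_i)=\diag(-u,u)$.
\item If $n$ indices are deleted or $n$ field values are lowered, the new quantities satisfy $\sum_i\Lambda_i'\|h_i-h'_i\|\le Cn$.
\item For any set $I$ of indices, $\sum_{i\in I}\Lambda_i\|h_i(s)-h_i(0)\|\le C(u+\sqrt{u|I|})$.
\item For $\lambda\ge1$ and $g=\diag(\lambda,1)$, we have $h_i(s)\le gh_i(\lambda^2s)g\le\lambda^2h_i(s)$. For $\wt h_i$ one takes $g=\diag(1,\lambda)$.
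\end{enumerate}
\end{lemma}
\begin{proof}
By continuity we may take the fields positive. Put $\wt P_s=(\wt P^{-1}+sJPJ)^{-1}$. Block elimination gives
\[
\wt{\mbf P}=\begin{pmatrix}\wt P+sRJ\wt P_sJR^*&\sqrt sRJ\wt P_s\\\sqrt s\wt P_sJR^*&\wt P_s\end{pmatrix},
\]
and (i) follows. The Ward identity gives $R^*\wt\Lambda R\le P$ and $\wt P\wt\Lambda\wt P\le\wt P$. Hence both $\tr\wt\Lambda\, sRJ\wt P_sJR^*$ and $\tr\wt\Lambda(\wt P-\wt P_s)$ are at most $u$. Together with Cauchy--Schwarz for the off-diagonal entry, this proves (iv).

The left side of (ii) is the partial trace of $\mbf R\mbf M-\mbf M\mbf R$. This equals $\sqrt s[\mbf e_1\mbf e_2^*,Y]$, where $Y$ is the partial trace of $J\mbf R$. It is Hermitian with vanishing $(2,1)$ entry, and so equals $\sqrt sY_{21}\diag(1,-1)$. Differentiating (i) gives $\sqrt sY_{21}=-u$.

By \eqref{eq:ward}, $\mbf\Lambda^{1/2}\mbf G\mbf\Lambda^{1/2}$ is a contraction. The operations in (iii) change $\mbf G$ by rank $O(n)$, so (iii) is a trace norm bound. Finally, (v) follows from $\mbf M(\lambda^2s)=g\mbf M(s)g^{-1}$ and the formulas for $\mbf P,\wt{\mbf P}$.
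\end{proof}

Our fields at the vertices are random. We place \emph{row leads} and \emph{column leads} on $[N]$ according to independent uniform Poisson processes with total means $k$ and $\wt k$. Then $\Lambda_i$ and $\wt\Lambda_i$ count the leads of each kind at $i$. We set
\begin{align}
\mc N:=k+\wt k+T,\qquad\epsilon:=\max(1/\mc N,\mc N/N),
\end{align}
and always assume that $\mc N^{1/5}\le k,\wt k\le N/L$ and $s\le\epsilon$. Note that $D\le C\log^2(1/\epsilon)$.

Adding a row lead at $i$ turns $h_i$ into $\hat h_i:=h_i(1+h_i)^{-1}$. Define
\[
\mu:=\frac1N\sum_{i\le N}\delta_{\hat h_i},\qquad\nu:=\frac1k\sum_{\text{row leads }a}\delta_{h_a},
\]
and similarly $\wt\mu,\wt\nu$. Let $\dist$ be the bounded Lipschitz distance. For a positive $2\times2$ matrix $Q$, let $\mu_Q$ be the law of $h_*Q(1+h_*Q)^{-1}$. Our control parameter is
\[
\mc W:=\dist(\nu,\mu_1)+\dist(\wt\nu,\mu_1).
\]

\subsection{Global Law}
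First consider $X-z$ without ports, with i.i.d.\ fields $\delta+{\rm Poi}(t)$, where $\delta>0$. The weighted graph converges locally to the tree in which each vertex has ${\rm Poi}(d)$ out-children and ${\rm Poi}(d)$ in-children. The Hermitisation on this unimodular tree is essentially self-adjoint, so empirical averages of diagonal entries of resolvents and of their products converge in probability; see \cite{AL,Bordenave}.

In particular, the empirical law of $P_{ii}$ converges to the law of a variable $h_{\delta,t}\le1/\delta$. It solves \eqref{eq:RDE} with an independent copy of the field added to each of $A$ and $B$. Let $F_{\delta,t}=\E[r/(r+AB)]$, which is the limit of $-zN^{-1}\tr R$. The measure $N^{-1}\sum_l\delta_{\tau_l}$ converges to a measure $\rho_{\delta,t}$ with mean $\sigma_{\delta,t}:=F'_{\delta,t}(r)$.

\begin{lemma}\label{lem:tree}
(a) Equation \eqref{eq:RDE} has a unique nonzero solution $h_*$ if $0<r<r_c$, and then $\P(h_*=0)=q$. It has none if $r\ge r_c$, and we then put $h_*=0$. For every $r>0$, $h_{\delta,t}(r')\to h_*(r)$ in law as $(\delta,t,r')\to(0,0,r)$. For small $\alpha>0$ we have $\E h_{\delta,t}^{2\alpha}\le C$, uniformly for $z\in\mbb K$ and small $\delta,t$.

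(b) For $z\in\mbb K$, small $t$ and $\delta^\alpha\le t$, we have $c\le\sigma_{\delta,t}\le C$. Uniformly in this range,
\[
\int\frac{\tau}{1+s\tau}\diff\rho_{\delta,t}(\tau)-\sigma_{\delta,t}\to0\quad\text{as }s/t\to0.
\]
\end{lemma}
The proof is in Appendices \ref{app:tree} and \ref{app:walk}. It follows that $F$ is continuous on $(0,\infty)$ and equals $1$ on $[r_c,\infty)$. It also follows that $F$ is locally Lipschitz on $(0,r_c)$, that $c\le\sigma\le C$ on $\mbb K$, and that $\sigma_{\delta,t}\to\sigma$ weakly in $L^2(\mbb K)$ in the range of (b).

\begin{lemma}\label{lem:global}
Fix $\beta>0$. There are uniformly bounded functions $\sigma_t$ converging weakly to $\sigma$ in $L^2(\mbb K)$, and numbers $\kappa_t\to0$ as $t\to0$, with the following property. Let $k=\wt k=tN$ and $s\to(2t)^{1+\beta}$. Then, with probability tending to one as $N\to\infty$,
\[
\mc W|_{s=0}\le\kappa_t,\qquad\frac{\Psi(2s)-\Psi(s)}{Ns}\ge\sigma_t(z)-\kappa_t.
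\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:identities}(ii) and (iii) we may delete the ports. The limiting proportion of singular values of $X-z$ below $y$ is at most $2y\E h_{y,0}\le Cy^\alpha$. Since $\mbf M$ is block triangular, its proportion of singular values below $y$ also vanishes as $y\to0$.

The same is true of $\mbf G^{-1}$. Indeed, a unit vector with $|\mbf G^{-1}v|\le y$ has $|\mbf\Lambda^{1/2}v|^2\le y$. If it vanishes where $\mbf\Lambda>y^{-1/2}$, it is then an approximate null vector of $\mbf G^{-1}-\mbf\Lambda$.

Consequently, adding $\delta$ to all fields changes $\mbf G$ by a matrix of small norm plus a matrix of small relative rank, as $\delta\to0$. The new matrix $\delta\mbf G$ is of the same form. Both $\mbf\Lambda^{1/2}\mbf G\mbf\Lambda^{1/2}$ and the new $\delta\mbf G$ are contractions. Hence $\nu,\wt\nu$ and, by Lemma \ref{lem:identities}(ii), $u/N$ change by amounts that vanish with $\delta$.

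Choose $\delta=\delta(t)$ small enough and put $\sigma_t=\sigma_{\delta,t}$. The claims now follow from Lemma \ref{lem:tree} and $\Psi(2s)-\Psi(s)\ge u(2s)/2$.
\end{proof}

\subsection{Self-consistent Equation}
The leads turn deterministic identities into estimates at typical vertices.

\begin{lemma}\label{lem:sampling}
The following hold, together with their column analogues.
\begin{enumerate}[label=(\alph*)]
\item If a given vertex or port is deleted, or a lead is added at a given place, the new measure satisfies $\E\dist(\mu,\mu')\le C/k$.
\item $\E\dist(\mu,\nu)\le Ck^{-c}$.
\item Let $\mbf y$ be a two-column matrix, independent of the leads and supported either on row indices or on column indices. For a row index $j\le N$ put $\mbf G_{\mbf yj}=\mbf y^*\mbf G\mbf e_j$, and let $\kappa_j$ be the infimum of all $\kappa\ge0$ with $\mbf G_{\mbf yj}\mbf G_{\mbf yj}^*\le\kappa\,\mbf y^*\mbf G\mbf y$. Then, for $K\ge1$,
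\[
\frac1N\sum_j\E[\min(\kappa_j,1);\|h_j\|\le K]\le CK^2/k.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Mecke's formula applied to Lemma \ref{lem:identities}(iii).

For (b), let $\varphi$ be bounded and Lipschitz, and let $\xi=\nu(\varphi)-\mu(\varphi)$. A superscript $+j$ denotes an extra row lead at $j$. Mecke's formula gives
\[
\E\xi^2=N^{-1}\sum_j\E\varphi(\hat h_j)(\xi^{+j}-\xi),
\]
which is $O(1/k)$ by (a) and Lemma \ref{lem:identities}(iii). Apply this to a Lipschitz partition of unity of mesh $k^{-c}$.

For (c), let $H=\mbf y^*\mbf G\mbf y+\varepsilon$ with $\varepsilon>0$. By \eqref{eq:ward}, the sum of $\tr H^{-1}\mbf G_{\mbf ya}\mbf G_{\mbf ya}^*$ over the leads is at most $2$. We have $\mbf G^{+j}_{\mbf yj}=\mbf G_{\mbf yj}(1+h_j)^{-1}$ and $H^{+j}\le H+\mbf G_{\mbf yj}\mbf G_{\mbf yj}^*$. With $g_j=\|H^{-1/2}\mbf G_{\mbf yj}\|^2$, Mecke's formula therefore gives
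\[
\frac kN\sum_j\E\,\frac{1}{(1+\|h_j\|)^2}\,\frac{g_j}{1+g_j}\le2.
\]
Now let $\varepsilon\to0$.
\end{proof}

Let primes refer to the system with index $i$ deleted. Let $\mbf a,\mbf b$ be the off-diagonal parts of row $i$ and column $i$ of $\mbf M$. The Schur complement formula says that $h_i,\wt h_i$ are the diagonal blocks of
\begin{align}
\begin{pmatrix}A_i&-Z_i\\Z_i^*&B_i\end{pmatrix}^{-1},\quad A_i=\Lambda_i+\mbf a\wt{\mbf P}'\mbf a^*,\quad B_i=\wt\Lambda_i+\mbf b^*\mbf P'\mbf b,\quad Z_i=-\mbf M_{ii}+\mbf a\mbf R'\mbf b.\label{eq:schur}
\end{align}
In particular $h_i\le A_i^{-1}$. The determinant of the matrix being inverted is at least $|\det Z_i|^2$, and also at least $\det A_i\det B_i$.

\begin{lemma}\label{lem:ports}
Fix $c_1>0$ and let $m\ge D^2$. There is $c_0>0$, depending only on $c_1$ and $x$, such that the following holds outside an event of probability $Le^{-cD}$. Suppose that $I:=\{j\le N:c_1\le\wt h_j\le1/c_1\}$ satisfies
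\begin{align}
|I|\ge c_1N,\qquad N^{-2}\sum_{i,j\in I}\|\wt{\mbf P}_{ij}\|_2^2\le1/m.\label{eq:rich}
\end{align}
Then $A_a\ge c_0$ for every port $a$. If there are at most $m/D$ row leads, then $A_a\ge c_0$ also holds in the system with all leads removed.
\end{lemma}
\begin{proof}
The matrix $\wt{\mbf P}$ is the reproducing kernel of the space of vectors $v$ with $(\mbf Mv)_i=0$ whenever $\Lambda_i=0$, with squared norm $\sum\wt\Lambda_j|v_j|^2+\sum_{\Lambda_i>0}\Lambda_i^{-1}|(\mbf Mv)_i|^2$. Thus $\wt{\mbf P}_{ij}=\xi_i\xi_j^*$, where $\xi_j$ is evaluation at $j$. By \eqref{eq:rich} and Cauchy--Schwarz, any projection $\Pi$ of corank $n$ satisfies
\[
N^{-1}\sum_{j\in I}\tr\xi_j(1-\Pi)\xi_j^*\le(n/m)^{1/2}.
\]

Let $H$ be the vertex block of $\wt{\mbf P}$ for the system without port $a$, and in the second case also without leads. Impose $v_a=0$, and in the second case also $(\mbf Mv)_i=0$ at the row leads. These are at most $2+2m/D$ conditions. A vector satisfying them belongs to the space of the new system, with no larger norm.

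Restricting the $\xi_j$ to this subspace, we see that \eqref{eq:rich} implies the following property of $H$. We have $H\ge(\xi_i\xi_j^*)_{ij}$ for some two-row matrices $\xi_j$ such that, for every projection $\Pi$ of corank at most $2D$, at least $c_1N/2$ indices $j$ satisfy
\[
\|\xi_j\|^2\le1/c_1,\qquad\xi_j\Pi\xi_j^*\ge c_1/2.
\]

Condition on an $H$ with this property. It is independent of $V\mbf e_a=\sum_lx_l\mbf e_{j_l}$, and $A_a\ge\xi\xi^*$ with $\xi=\sum_lx_l\xi_{j_l}$. Group the terms of $\xi$ in pairs, and let $\delta_l$ be the difference within the $l$-th pair. Call this pair good if $\|\delta_l\|\le C$ and $\delta_l\Pi_l\delta_l^*\ge c$, where $\Pi_l$ projects off the rows of $\delta_1,\dots,\delta_{l-1}$. To see that a pair is good with conditional probability at least $c$, project off the rows of its first term as well and apply the property to its second term. So there are $cD$ good pairs, except with probability $e^{-cD}$.

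Goodness does not depend on the order within pairs. Conditioning on everything but the order in the good pairs, we have $\xi=\xi_0+\frac12\sum\pm\delta_l$ with independent signs. For a unit vector $y\in\mbb C^2$, different choices of signs give values of $y^*\xi$ at distance at least $\sqrt c$, as one sees from the last sign that differs. Hence $|y^*\xi|<\sqrt c/2$ has probability at most $2^{-cD}$.

Only unit vectors with $|y^*\xi_0|\le CD$ are relevant. In the norm $|y^*\xi_0|+CD|y|$ they have a $(\sqrt c/8)$-net of size $D^C$. A union bound over the net and the ports completes the proof.
\end{proof}

If $\dist(\wt\mu,\mu_1)$ is a small constant, the first condition in \eqref{eq:rich} holds for a suitable $c_1$. By Lemma \ref{lem:sampling}(c), the second holds for $m=\wt k^{3/4}$ with probability $1-C\wt k^{-1/4}$.

We now state the rigidity of the $2\times2$ cavity equation, which is proved in Appendix \ref{app:stability}.

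\begin{lemma}\label{lem:stability}
Fix $\alpha>0$. There is $\delta_1>0$ such that the following holds for $z\in\mbb K$, $\ms C\ge1$ and $\varepsilon\in(0,1)$. Let $h,\wt h\ge0$ be random $2\times2$ matrices whose laws are within Prokhorov distance $\delta_1$ of that of $h_*1_2$, and assume
\[
\P(\|h\|>y)+\P(\|\wt h\|>y)\le\ms Cy^{-\alpha}+\varepsilon,\qquad y>0.
\]
Let $A=\sum w_l\wt h_l$ and $B=\sum w_lh_l$ be independent ${\rm Poi}(d)$ sums. Suppose that the laws of $h,\wt h$ are within Prokhorov distance $\varepsilon$ of those of $B(r+AB)^{-1}$ and $A(r+BA)^{-1}$ respectively. Then they are within $C\ms C^C\varepsilon^c$ of those of $h_*Q$ and $h_*Q^{-1}$, for some matrix $c\le Q\le C$.
\end{lemma}

\begin{proposition}\label{prop:local}
There is $\delta_0>0$ such that the following holds for $z\in\mbb K$, outside an event of probability $C\epsilon^c$. If $\mc W\le\delta_0$, then there is a matrix $c\le Q\le C$ with
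\begin{align}
\dist(\nu,\mu_Q)+\dist(\wt\nu,\mu_{Q^{-1}})&\le C\epsilon^c,\label{eq:local1}\\
\|Q-1\|&\le\log^C(1/\epsilon)\,\frac{u+|k-\wt k|}{\mc N}+C\epsilon^c.\label{eq:local2}
\end{align}
\end{proposition}
\begin{proof}
Let $\chi\in[0,1]$ be a Lipschitz function of $\dist(\mu,\mu_1)+\dist(\wt\mu,\mu_1)$ that equals $1$ below $2\delta_0$ and $0$ above $3\delta_0$. By Lemma \ref{lem:sampling}(b) we may work on $\{\chi=1\}$ and with $\mu$ in place of $\nu$. Let $K=\epsilon^{-b}$, where $b>0$ is small enough that the errors $K^C\epsilon^c$ below are positive powers of $\epsilon$. For a function $\varphi$ of $h$, write $\langle\varphi\rangle=N^{-1}\sum_{i\le N}\varphi(h_i)$.

Delete vertex $1$. Up to an event of probability $C\epsilon$, it has no lead, no loop and no edge to a port. Its out-neighbours and in-neighbours are then ${\rm Poi}(d)$ families of independent uniform vertices. The \emph{value} of a neighbour $j$ is $\wt h'_j$ for an out-neighbour and $h'_j$ for an in-neighbour.

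Apply Lemma \ref{lem:sampling}(c) to the primed system, with $\mbf y$ a single neighbour or $\mbf y=\mbf a^*$, and truncate the degrees and weights at a small power of $1/\epsilon$. Outside an event of probability $K^C\epsilon^c$ we obtain:
\begin{itemize}
\item if all out-neighbours have values of norm at most $K$, then $A_1=\sum w_l\wt h'_{j_l}+O(K\epsilon^c)$;
\item if all in-neighbours have values of norm at most $K$, then $B_1=\sum w_lh'_{j_l}+O(K\epsilon^c)$, and $Z_1=Z+A_1^{1/2}E$ with $\|E\|\le\epsilon^c$.
\end{itemize}

\paragraph{Step 1: tails.} In the second situation we claim that
\begin{align}
\|h_1\|\le\|Z^{-1}\|^2(\|B_1\|+\|E\|^2).\label{eq:hB}
\end{align}
Let $(h_1y,y')$ be the image of $(y,0)$ under the inverse in \eqref{eq:schur}. Then
\[
y^*h_1y=|A_1^{1/2}h_1y|^2+|B_1^{1/2}y'|^2,\qquad Z^*h_1y=-B_1y'-E^*A_1^{1/2}h_1y.
\]
So $|Z^*h_1y|^2\le(\|B_1\|+\|E\|^2)y^*h_1y$, and taking a top eigenvector gives \eqref{eq:hB}.

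Let $\mc A$ be the event that all out-neighbours have values of norm at most $1/a$ and $\sum w_l\wt h'_{j_l}\ge2a$. Fix $q'\in(q,1/d)$. For small $a$ and $\delta_0$, on $\{\chi'>0\}$ the conditional probability of $\mc A^c$ given the primed system is at most $q'$.

Let $\varphi(h)=(1+\min(\tr h,K))^\alpha$. Off the exceptional event,
\[
\varphi(h_1)\le C+1_{\mc A^c}\sum_{\text{in-neighbours}}(1+Cw_l)^\alpha\varphi(h'_{j_l}).
\]
On $\mc A$ this follows from $h_1\le A_1^{-1}$. On $\mc A^c$ it is trivial if some $\tr h'_{j_l}$ exceeds $K$, and it follows from \eqref{eq:hB} otherwise. The two families of neighbours are independent. By exchangeability and Lemma \ref{lem:sampling}(a),
\[
\E\chi\langle\varphi\rangle\le C+dq'\E(1+Cw)^\alpha\,\E\chi\langle\varphi\rangle+K^C\epsilon^c.
\]
For small $\alpha$ the coefficient is less than one, so $\E\chi\langle\varphi\rangle\le C$. The same holds for $\wt h$.

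\paragraph{Step 2: the equation.} Now let $\varphi$ be a bounded Lipschitz function of $\hat h$. Let $\Phi$ be the mean of $\varphi(B(r+AB)^{-1})$ when the summands of $A,B$ are drawn from the empirical laws of $\wt h_i,h_i$. In this mean we insert a Lipschitz cutoff. It equals one if the number of summands, their weights and their norms are at most $K/2$, and it vanishes if one of them exceeds $K$.

By the determinant bound after \eqref{eq:schur}, $\Phi$ is $K^C$-Lipschitz in $(\mu,\wt\mu)$. The two statements above, Step 1 and $\|Z-z\|\le\epsilon^{1/2}$ give
\[
\E\chi'\bigl|\E[\varphi(h_1)\mid\text{primed system}]-\Phi'\bigr|\le K^C\epsilon^c+CK^{-\alpha}.
\]
With $\xi=\langle\varphi\rangle-\Phi$, exchangeability and Lemma \ref{lem:sampling}(a) then give
\begin{align}
\E\chi\xi^2=\E\chi\xi(\varphi(h_1)-\Phi)=\E\chi'\xi'(\varphi(h_1)-\Phi')+O(K^C\epsilon^c)=O(\epsilon^c).\label{eq:variance}
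\end{align}
Use a partition of unity and Markov's inequality. Outside an event of probability $C\epsilon^c+C/\ms C$, the empirical laws on $\{\chi=1\}$ satisfy the hypotheses of Lemma \ref{lem:stability} with $\varepsilon=\epsilon^c$. Taking for $\ms C$ a small enough power of $1/\epsilon$ proves \eqref{eq:local1}.

\paragraph{Step 3: the matrix $Q$.} Let $A_D,B_D$ be independent sums of $D$ copies of $wh_*$, and put
\[
m_D=\E[(A_D+\vartheta r/B_D)^{-1};A_D,B_D\ge1].
\]
Then $D^{-C}\le m_D\le1$, and $\P(A_D<1)\le e^{-cD}$. We claim that the ports contribute $Tm_D(Q-Q^{-1})+O(\mc N\epsilon^c)$ to the sum in Lemma \ref{lem:identities}(ii).

If $\mc N\ge L^2$, this is trivial, because each port contributes $O(1)$. Otherwise $\epsilon\ge L^{-2}$, and Lemma \ref{lem:ports} bounds $h_a,\wt h_a$ by $1/c_0$ at all ports. We repeat \eqref{eq:variance} for the average over ports, deleting a port instead of a vertex. The sums now have $D$ terms, which costs a factor $D^C$, and $Z$ is replaced by $\vartheta Z$. We also require in the cutoff that $A,B\ge c$; by Step 2 this costs $O(\epsilon^c)$. Deleting a port changes the port average by $O(1/T)$, by Lemma \ref{lem:identities}(iii). We obtain
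\[
L^{-1}\sum_ah_a=m_DQ+O(\epsilon^c),\qquad L^{-1}\sum_a\wt h_a=m_DQ^{-1}+O(\epsilon^c),
\]
which proves the claim.

With $\psi(\lambda)=\E[\lambda h_*/(1+\lambda h_*)]$, Lemma \ref{lem:identities}(ii) now reads
\[
k\psi(Q)-\wt k\psi(Q^{-1})+Tm_D(Q-Q^{-1})=\diag(-u,u)+O(\mc N\epsilon^c).
\]
As a function of an eigenvalue of $Q$, the left side has derivative at least $cm_D\mc N$, and its value at $1$ is $O(|k-\wt k|)$. This gives \eqref{eq:local2}.
\end{proof}

\subsection{Removal of the Leads}
\begin{proposition}\label{prop:flow}
Let $z$ be uniform on $\mbb K$. Then Theorem \ref{thm3}(b) holds. Moreover, in the system without leads,
\begin{align}
\E(\sigma(z)-\mc Y_*)_+=o(1),\qquad\mc Y_*:=\frac1N\sum_l\frac{\tau_l}{1+T^{1/2}\tau_l/N}.\label{eq:lower}
\end{align}
\end{proposition}
\begin{proof}
Fix $t\le1/L$ and a small $\beta>0$. Start with $k=\wt k=tN$ and let each lead disappear at rate one. At time $y$ the leads are Poisson with $k=\wt k=tNe^{-y}$, and we stop when $k=T^{1/2}$. Along the flow set $s=\mc N\epsilon^\beta/N$, which decreases in $y$. For every $b>0$ we have $\int\epsilon^b\diff y\le L^{-c}$ for large $L$.

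\paragraph{Step 1: continuity.} We claim that, with probability $1-L^{-c}$, we have $\mc W\le\delta_0$ at all times for each of the parameters $0,s,2s$.

Take a time grid of small fixed mesh $\kappa$. A union bound shows that, with the stated probability, the following hold at every grid time:
\begin{itemize}
\item the implication in Proposition \ref{prop:local}, for all three parameters;
\item $u(2s)\le2s\sum\tau_l\le\mc N\epsilon^{\beta/2}$, by \eqref{eq:area} and Markov's inequality;
\item there are at most $2k$ leads of each kind, and at most $2\kappa k$ of them disappear before the next grid time.
\end{itemize}
Initially $\mc W\le\delta_0$, by Lemma \ref{lem:global} and Lemma \ref{lem:identities}(iv). If $\mc W\le\delta_0$ at a grid time, then \eqref{eq:local1} and \eqref{eq:local2} improve this to $\mc W\le\delta_0/2$. By Lemma \ref{lem:identities}(iii) and (v), $\mc W$ changes by $O(\kappa)$ until the next grid time. This proves the claim.

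For the parameter $0$ we can continue this argument while only the row leads disappear, until $k=T^{1/4}$ and $\wt k=T^{1/2}$. At that point \eqref{eq:rich} holds with $m=T^{3/8}$, and there are fewer than $m/D$ row leads, with probability $1-L^{-c}$. By Lemma \ref{lem:ports}, $h_a\le1/c_0$ at every port of the system without leads. In that system the port block of $P$ is $\eta(\eta^2+\Gamma\Gamma^*)^{-1}$. Exchanging rows and columns completes the proof of Theorem \ref{thm3}(b).

\paragraph{Step 2: the drift.} Return to the symmetric flow, and consider
\[
\mc Y:=\frac{\Psi(2s)-\Psi(s)}{Ns}=\frac1N\sum_l\int_1^2\frac{\tau_l\diff v}{1+vs\tau_l}.
\]
Decreasing $s$ increases $\mc Y$. By Lemma \ref{lem:identities}(i), the loss of a row lead $a$ changes $Ns\mc Y$ by
\[
j_a=\log\det(1-h_a(2s))-\log\det(1-h_a(s)),
\]
and similarly for column leads. Lemma \ref{lem:identities}(v), applied to the system without that lead, gives $|j_a|\le C$. Thus
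\[
\mathrm d\mc Y\ge(Ns)^{-1}\sum_aj_a\diff y+\mathrm d\mc M,
\]
where the martingale $\mc M$ satisfies $\E\sup\mc M^2\le C\int k(Ns)^{-2}\diff y=o(1)$.

Suppose that \eqref{eq:local1} holds for $s$ and $2s$, with matrices $Q_1,Q_2$. Truncate the two logarithms in $j_a$ at a small multiple of $\log(1/\epsilon)$. This affects a proportion $O(\epsilon^c)$ of the leads, and changes each $j_a$ by $O(1)$. We find
\[
\sum_aj_a=k\tr\bigl(\omega(Q_1)-\omega(Q_2)\bigr)+O(k\epsilon^c),\qquad\omega(\lambda):=\E\log\bigl[(1+\lambda h_*)(1+h_*/\lambda)\bigr].
\]
The key point is that $\omega'(1)=0$.

The exponents $c$ here and in Proposition \ref{prop:local} do not depend on $\beta$, so we may assume $c\ge2\beta$. Whenever $\mc Y\le\sigma_t(z)$, we have $u(2s)\le2Ns\mc Y\le C\mc N\epsilon^\beta$. Then \eqref{eq:local2} gives $\|Q_i-1\|^2\le C\epsilon^{3\beta/2}$, and the drift $(Ns)^{-1}\sum j_a$ is $O(\epsilon^{\beta/2})$. At each time the exceptional event of Proposition \ref{prop:local} has probability $O(\epsilon^{2\beta})$, and on it the drift is $O(\epsilon^{-\beta})$.

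Hence, on the event of Step 1, the integral of the absolute drift over the times with $\mc Y\le\sigma_t(z)$ is $o(1)$ in mean. Integrate from the last time at which $\mc Y>\sigma_t(z)$, or from time zero if there is none. The jumps of $\mc Y$ are $O(T^{\beta-1})$. By Lemma \ref{lem:global}, the final value is at least $\sigma_t(z)-o(1)$ with probability $1-o(1)$.

Removing the remaining $O(T^{1/2})$ leads changes $\mc Y$ by $O(T^{\beta-1/2})$, and afterwards $\mc Y\le\mc Y_*$. Therefore $\E(\sigma_t-\mc Y_*)_+=o(1)$, with a bound that is the same for all fixed $t\le1/L$. By Mazur's lemma, finite convex combinations of these $\sigma_t$ approximate $\sigma$ in $L^2(\mbb K)$. Convexity of the positive part gives \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
The lower bound \eqref{eq:lower} is complemented by an upper bound on the total mass.

\begin{lemma}\label{lem:jensen}
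Let $\mc U(z)$ be either $\log\det G^{-1}$ for the system without leads, or $\log|\det(X-z)|^2$. For $0<\rho<r_c<\rho_1$,
\[
\limsup_{N\to\infty}\frac1{4N}\E\int_{|z|^2<\rho_1}\log_+\frac{|z|^2}\rho\,\Delta\mc U(\mathrm d^2z)\le\int_{\mbb B}\log_+\frac{|z|^2}\rho\,\sigma(z)\diff^2z.
\]
\end{lemma}
\begin{proof}
Let $\phi_N(y)+y$ be the average of $N^{-1}\E\,\mc U$ over $|z|^2=e^y$. Then $\phi_N''$ is the image of $\E\Delta\mc U/(4\pi N)$ under $z\mapsto\log|z|^2$. Since $\mc U\ge\log|\det(X-z)|^2+2L\log\eta$, Jensen's formula gives $\liminf\phi_N\ge0$.

The determinant increases with the fields. Raise the vertex fields to $\delta$ and take the Schur complement onto the ports. This gives
\[
\E\,\mc U\le\E\log\det(\delta^2+|X-z|^2)+O_{L,\delta}(1).
\]
After dividing by $N$ and subtracting $y$, the right side converges to a function with derivative $F_{\delta,0}(e^y)-1$. By the arithmetic--geometric mean inequality this function is at most $Ce^{-y}$. Letting $\delta\to0$, we obtain
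\[
\limsup\phi_N(y)\le\phi(y):=\int_y^\infty(1-F(e^{v}))\diff v.
\]
Since $\phi=0$ on $[\log r_c,\infty)$, convexity shows that $\phi_N$ and $\phi_N'$ tend to zero at $\log\rho_1$. Integration by parts bounds the left side of the lemma by $\pi\phi(\log\rho)$. This equals the right side, because $F$ is absolutely continuous on $[\rho,\infty)$.
\end{proof}

Take the first choice of $\mc U$. On $\mbb B$ we have the inequalities between measures
\[
\frac{\Delta\mc U}{4N}\ \ge\ \frac1N\sum_l\tau_l\diff^2z\ \ge\ \mc Y_*\diff^2z\ \ge\ \min(\mc Y_*,\sigma)\diff^2z .
\]
The bound \eqref{eq:lower} holds on every compact annulus in $\mbb B$. Together with Lemma \ref{lem:jensen}, it shows that on each such annulus all four measures differ from $\sigma\diff^2z$ by $o(1)$ in expected total variation. In particular, for $z$ uniform on $\mbb K$, both $N^{-1}\sum\tau_l-\sigma(z)$ and $N^{-1}\sum\tau_l-\mc Y_*$ tend to zero in probability. Since $T\to\infty$, the latter forces $\max\tau_l/N\to0$.

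The Schur complement of $\mbf M$ onto the ports is
\[
\begin{pmatrix}\Gamma(0)&\sqrt{Ns}\,\Gamma'(0)\\0&\Gamma(0)\end{pmatrix}.
\]
The elimination used in Lemma \ref{lem:identities} therefore gives $\Psi(s)=\log\det(1+Ns\Theta_1^*\Theta_1)$. So the nonzero eigenvalues of $\Theta_1^*\Theta_1$ are the nonzero $\tau_l/N$. This verifies (a) and (b) of Definition \ref{def2}.

Finally, $\ell(\zeta)=\mc U(z_\zeta)$. For each fixed disk, condition (c) follows from the total variation bound, Fubini's theorem and the $L^1$ continuity of translations of $\sigma$. Letting $\delta_L\to0$ slowly proves Theorem \ref{thm3}(a).\qed

\section{Proof of Theorem \ref{thm1}}\label{sec4}
A \emph{pendant forest} is a finite directed forest with some additional directed half-edges. Its edges and half-edges carry random weights, whose joint law has a bounded density with respect to independent copies of $x$. Let $X^+$ be the matrix obtained by attaching the half-edges to independent uniform vertices of $X$.

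\begin{lemma}\label{lem:plant}
For a fixed pendant forest, the laws of the nonzero spectra of $X^+$ and $X$ have total variation distance tending to zero as $N\to\infty$.
\end{lemma}
\begin{proof}
Let the forest have $m$ vertices and $j$ components. Let $X'$ have size $N+m$ and the same entry law as $X$. Consider the ordered $m$-tuples of vertices whose incident edges in $X'$ form exactly a copy of the forest, with half-edges ending at distinct outside vertices. Let $n(X')$ be their number, each weighted by the density of its weights.

Then $\E n\simeq N^j$, with constants depending on the forest. Pairs of copies that overlap or are joined by an edge have at most $2j-1$ components, and contribute $O(N^{2j-1})$ to $\E n^2$. The other pairs contribute $(1+O(1/N))(\E n)^2$. Thus $n/\E n\to1$ in $L^2$.

Up to $O(1/N)$ in total variation, $n/\E n$ is the density of a random relabelling of $X^+$ with respect to $X'$. So the spectra of $X^+$ and $X'$ are asymptotically equal in law. Apply this also to the forest consisting of $m$ isolated vertices.
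\end{proof}

Fix $x_0\ne0$ in the support of $x$. We take $\vartheta=1$ if $|z|>|x_0|$ and $\vartheta=0$ if $|z|<|x_0|$. From now on
\[
\gamma=10^{-3},\qquad n=\lceil T^{22}\rceil,
\]
and constants may depend on $z$. Given a random variable $\omega$, an \emph{$m$-star} is the vector $(L/m)^{1/2}\sum_{b\le m}\omega_b\mbf e_{a_b}\in\mbb C^L$, with independent copies $\omega_b$ of $\omega$ and independent uniform ports $a_b$.

\begin{lemma}\label{lem:forest}
For almost every $z$ there is a bounded random variable $\omega$, with $\E\omega=\E\omega^2=0$ and $\E|\omega|^2=1$, such that the following holds. Given $t_1,\dots,t_n\in(0,T]$, there are integers $m_l\simeq L^{1/3}$ and complex numbers $t_l'$ with $|t'_l|/t_l=1+O(L^{-1/3})$. Let
\begin{align}
W=\sum_{l\le n}t_l'Y_l\wt Y_l^T,\qquad Y_l,\wt Y_l\text{ independent $m_l$-stars}.\label{eq:W}
\end{align}
For each $\varepsilon>0$ there is a finite mixture of pendant forests, not depending on $N$, with the following property. With probability $1-o(1)$, on any fixed disk, $\det(X^+-z_\zeta)$ has the same zeros as
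\[
\mf p(\zeta)\det\bigl(\Gamma(\zeta)+\eta W+E(\zeta)\bigr),
\]
where $E$ is holomorphic and $\|E\|\le\varepsilon$.
\end{lemma}
\begin{proof}
Eliminating the interior vertices of a directed path with weights $x_1,\dots,x_j$ replaces it by one edge of weight $z_\zeta\prod_i(x_i/z_\zeta)$. The determinant is divided by a power of $-z_\zeta$. For a fixed forest, replacing $z_\zeta$ by $z$ in these weights costs $O(N^{-1/2})$.

An \emph{arm} is a path of random length whose weights are independent copies of $x'$, a version of $x$ conditioned to be bounded. For almost every $z$, neither $u_1=\E x'/z$ nor $u_2=\E x'^2/z^2$ is a positive real number. Any such number $u$ has a power with ${\rm Re}\,u^j\le0$. It is then a root of $y^{2j}-2({\rm Re}\,u^j)y^j+|u|^{2j}$, which has nonnegative coefficients. Multiply the two polynomials for $u_1,u_2$ with each other and with $y$, normalise, and use the result as the generating function of the length. The effective weight of an arm and its square then have mean zero. Let $\omega$ be this weight, normalised.

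For each $l\le n$ take two new vertices. Join $m_l$ uniform ports to the first by arms, join the first to the second by a \emph{bridge} of $j_l$ edges, and join the second to $m_l$ uniform ports by arms. Condition the weights of the bridges to lie as close to $x_0$ as we wish. The chosen ports are all distinct with probability $1-O(n^2L^{-1/3})=1-o(1)$, and then no cycle is created. Otherwise we use the empty forest.

If $\vartheta=1$, each port is a new vertex with $D$ outgoing and $D$ incoming half-edges. Eliminating all other new vertices adds $\eta W$ to the port block of $M$, up to an arbitrarily small error, where
\[
t'_l=C_z(x_0/z)^{j_l}m_l/T
\]
and $C_z\ne0$. Since $|x_0/z|<1$ and $Tt_lL^{-1/3}\to0$, we can choose first $j_l\ge1$ and then $m_l$ as required.

If $\vartheta=0$, we put the outgoing half-edges of a port on an additional vertex, which is reached from the port by a path of $j$ edges with weights close to $x_0$. We do the same for the incoming half-edges. After elimination, $U$ and $V$ are multiplied by approximately $(x_0/z)^j$. Divide the port rows and columns by the exact factors. The port block becomes $-z(z/x_0)^{2j}+\eta W$, up to an arbitrarily small error, where now $j_l-2j$ replaces $j_l$ in the formula for $t_l'$. Since $|x_0/z|>1$, we can choose negative values of $j_l-2j$ as required, and then take $j$ large.
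\end{proof}

We use the following theorem of Zhai \cite{Zhai}. Let $\xi_1,\dots,\xi_m$ be i.i.d.\ centred vectors in $\mbb R^p$ with $|\xi_i|\le b$. Then $m^{-1/2}\sum\xi_i$ is within $2$-Wasserstein distance $5b\sqrt{p/m}\,(1+\log m)$ of the centred Gaussian with the same covariance.

\begin{lemma}\label{lem:compare}
Fix $R>0$, and let $\zeta_1,\dots,\zeta_D$ be equally spaced on $|\zeta|=2R$. Let $(\mf p,\Gamma,\eta)$ be deterministic and as in Theorem \ref{thm2}. Suppose that the bounds of Theorem \ref{thm3}(b) hold at $0,\zeta_1,\dots,\zeta_D$, both for $\eta$ and for $\eta_1=T^{64}/L$. Let $W$ be given by \eqref{eq:W} with $t_l=\varsigma_l/L$. Then $S$ and $W$ can be coupled so that
\[
\sup_{|\zeta|\le R}|f_W(\zeta)-f_S(\zeta)|\le CT^{-5},\qquad|f_S(0)|\ge T^{-4},
\]
with probability tending to one as $L\to\infty$.
\end{lemma}
\begin{proof}
Condition on $\Sigma$. By tightness we may treat $\ms C$ in Lemma \ref{lem:spherical} as a constant. In particular $t_l\le T$.

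At one of the given points, let $g_i$ be the singular values of $\Gamma$ and put $b_i=\eta^2/(\eta^2+g_i^2)$. By assumption $\sum b_i\le CT$. Let $I\subset[L]$ contain each $i$ independently with probability $b_i$. Then
\[
\frac{[t^p]\det(\Gamma^*\Gamma+t\eta^2)}{\det(\Gamma^*\Gamma+\eta^2)}=\P(|I|=p).
\]
Also $e^\ell/|\mf n|^2\le C$ by Lemma \ref{lem:chart}. So \eqref{eq:L2} gives $\E|f_S(0)|^2\le CT^6$, and \eqref{eq:symmetry} yields the lower bound on $|f_S(0)|$. We now modify $S$ in three steps, and estimate the change in $f$ at each $\zeta_j$.

First replace $\Sigma$ by $\Sigma_n$. By \eqref{eq:L2} and Lemma \ref{lem:spherical}, the mean square change is at most $CT^{10}/n\le CT^{-12}$.

Next pass to the matrix \eqref{eq:W} with standard Gaussian vectors in place of the stars. The phases of the $t'_l$ do not affect its law. By the polar decomposition of the two $L\times n$ Gaussian matrices, it can be written as $OE_1\Sigma_nE_2\wt O^*$. Here $E_1,E_2$ are independent of $O,\wt O$, and $\|E_i-1\|\le CL^{-1/3}$ with probability tending to one. On that event, \eqref{eq:L2} bounds the mean square change by $Cn^2L^{-2/3}T^6\le T^{-12}$.

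Finally replace the Gaussian vectors by stars, one at a time. Both kinds of vector have mean zero and identity covariance. In the singular bases of $\Gamma$, the Cauchy--Binet formula expresses $f_W$, up to a bounded factor, as
\[
\sum_{\substack{I'\subset[L],\,I''\subset[n]\\|I'|=|I''|}}\P(I=I')^{1/2}\Bigl(\prod_{l\in I''}t_l'\Bigr)\det(Y_l(i))_{i\in I',l\in I''}\det(\wt Y_l(i))_{i\in I',l\in I''}.
\]
Distinct monomials here are orthonormal, and $p!^2e_p(\diag|t'_l|^2)\le2v_p$. Hence the coefficients of $Y_l(1),\dots,Y_l(L)$ are mutually orthogonal, and the $i$-th has mean square at most $C\E[v_{|I|};i\in I]\le CT^6b_i$. Replacing $Y_l$ by a coupled vector $Y_l'$ therefore changes $f_W$ in mean square by at most
\begin{align}
CT^6\sum_ib_i\,\E|Y_l(i)-Y'_l(i)|^2.\label{eq:influence}
\end{align}

We now use the assumption at $\eta_1$. It gives $\sum_{g_i>\eta_1}b_i\le C(\eta/\eta_1)^2T^{64}=CT^{-62}$. It also shows that there are at most $CT^{64}$ singular vectors $u_i$ with $g_i\le\eta_1$, and that they satisfy $\sum_i|u_i(a)|^2\le CT^{64}/L$ for every $a$. Collect the components of a star along these vectors, for all the points $\zeta_j$. The result is a normalised sum of $m_l$ i.i.d.\ vectors whose dimension and squared norm are at most $CDT^{64}$. Since $\E\omega=\E\omega^2=0$, its real covariance is the Gaussian one.

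By Zhai's theorem, we can couple these components with an $L^2$ error of at most
\[
CDT^{64}L^{-1/6}\log L\le T^{-31}.
\]
Then \eqref{eq:influence} is at most $CT^{-56}$. The same argument applies to $\wt Y_l$. With independent couplings, the $2n$ replacements change $f_W(\zeta_j)$ by at most $CnT^{-28}\le CT^{-6}$ in $L^2$.

Altogether, $|f_W-f_S|\le T^{-5}$ at all the $\zeta_j$ with probability tending to one. The same second moment formulas, with $|I|\le L$, show that $|f_W|+|f_S|\le L^4$ on $|\zeta|\le4R$ with probability tending to one. By discrete Fourier inversion, the Taylor coefficients $c_p$ of $f_W-f_S$ satisfy $|c_p|(2R)^p\le T^{-5}+CL^42^{-D}$ for every $p$. Summing the series on $|\zeta|\le R$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
It suffices to prove \eqref{eq:main} over a compact annulus $\mbb K\subset\mbb B$ that avoids $|z|=|x_0|$. Choose $R$ so that $f(\sigma(z)^{1/2}\zeta)$ is supported in $|\zeta|<R$ for almost all $z\in\mbb K$.

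Let $\Omega$ be the event that the matrices in \eqref{eq:ports} satisfy the hypotheses of Lemma \ref{lem:compare} with $\sigma=\sigma(z)$. Apply Theorem \ref{thm3} with the exponents $\gamma$ and $64\gamma$, using part (b) on a slightly larger annulus for the $D$ shifted points. Since $DL^{-c}\to0$,
\begin{align}
\int_{\mbb K}\P(\Omega^c\mid z)\diff^2z=o(1).\label{eq:Omega}
\end{align}

Fix $z$ as in Lemma \ref{lem:forest}. Sample $\Sigma$ independently of $X$, and attach the corresponding forest; if $\varsigma_1>LT$, attach nothing. For fixed $L$ the law of the forest does not depend on $N$. By Lemma \ref{lem:plant} and dominated convergence, we may therefore replace $X$ by $X^+$ in the first expectation in \eqref{eq:main}.

As a polynomial in the entries of $W$, the function $f_W$ has coefficients of modulus at most $e^{\ell/2}/|\mf n|$, which is bounded on $\Omega$. Choosing $\varepsilon=\varepsilon(L)$ small enough in Lemma \ref{lem:forest}, we can ensure that $E$ changes $f_W$ by at most $T^{-5}$.

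By Lemma \ref{lem:compare}, on $\Omega$ and with probability $1-o(1)$, the zeros of $\det(X^+-z_\zeta)$ in $|\zeta|<R$ are those of a holomorphic function within $O(1/T)$ of $f_S/f_S(0)$. The latter functions are tight and equal $1$ at the origin. By Hurwitz's theorem and Theorem \ref{thm2}, the integrand in \eqref{eq:main} is at most $\P(\Omega^c\mid z)+o(1)$. Now \eqref{eq:Omega} and dominated convergence prove \eqref{eq:main}.

For the last assertion, let $g\ge0$. Averaging the local counts over $z$, we obtain from \eqref{eq:main} and Fatou's lemma that $\liminf N^{-1}\E\sum g(\lambda_i)\ge\pi^{-1}\int_{\mbb B}g\sigma$. Lemma \ref{lem:jensen}, with $\mc U=\log|\det(X-z)|^2$, shows that there is no further mass on any compact subset of $\mbb C\setminus\{0\}$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:tree}(a)}\label{app:tree}
We write $h=h_{\delta,t}$, and $A,B$ include the fields. We start with an identity that is also used in Appendix \ref{app:walk}. Define
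\[
\ms w(y):=d\,\E\frac{ywh}{(1+ywh)^2},\qquad\ms v(y):=\delta y+\frac{ty}{(1+y)^2},\qquad\bar{\ms w}:=\ms w+\ms v .
\]
For $b>0$, let $h^+$ and $h^-$ be the values of $B/(r+AB)$ after adding $b$ to $B$ and to $A$ respectively. Put
\[
\pi^+=\frac{rb}{(r+A(B+b))(B+b)},\qquad\pi^-=bh^-.
\]
Mecke's formula for $A$ gives
\[
\E\bar{\ms w}(h^+)\pi^+=\E\frac{rbA}{(r+A(B+b))^2},\qquad\E\bar{\ms w}(h^-)\pi^-=\E\frac{bAB^2}{(r+(A+b)B)^2}.
\]
Exchange $A$ and $B$ in the first expression and add. The sum is $\E[bh/(1+bh)^2]$. Taking $b=wy$ and averaging over $w$, we get
\begin{align}
d\,\E[\bar{\ms w}(h^+)\pi^++\bar{\ms w}(h^-)\pi^-]=\ms w(y),\qquad y>0.\label{eq:stationary}
\end{align}

Take a sequence $(\delta,t,r')\to(0,0,r)$ along which $h$ converges in law on $[0,\infty]$. The limit $h_0$ solves $h_0\overset{\rm law}=1/(A+r/B)$.

\paragraph{The limit is finite.} Put $a=\P(h_0=\infty)$ and $a'=\P(h_0>0)$. Then
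\[
a=e^{-da'}(1-e^{-da}),\qquad a'=e^{-da}(1-e^{-da'}).
\]
Suppose $a>0$. Then $a/(e^{da}-1)=a'/(e^{da'}-1)$, so $a=a'$. Hence $A$ and $B$ tend to $0$ with probability $p=e^{-da}$ and to $\infty$ otherwise, and $dp=da/(1-e^{-da})>1$.

The function $\log\ms w$ is $1$-Lipschitz in $\log y$. Along a subsequence, $\ms w/\ms w(1)$ therefore converges locally uniformly to a function $\psi(y)\ge e^{-|\log y|}$. By \eqref{eq:stationary} and Fatou's lemma,
\[
\psi(y)\ge dp\,\bigl[p\,\E\psi(wy/r)+(1-p)\E\psi(1/(wy))\bigr].
\]
Restrict $w$ to a large compact subset of $(0,\infty)$ and iterate. This gives $1\ge\kappa^n\E e^{-|\xi_n|}$ for some $\kappa>1$. Here $\xi_0=0$, and $\xi_{n+1}=\pm\xi_n+c_n$ with i.i.d.\ pairs $(\pm,c_n)$, where $c_n$ is bounded and the sign is negative with probability $1-p$. Since $0<p<1$, the mean $\E\xi_n$ stays bounded, and hence $\E\xi_n^2=O(n)$. Jensen's inequality gives $1\ge\kappa^ne^{-C\sqrt n}$, a contradiction. So $a=0$ and $a'\in\{0,1-q\}$.

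\paragraph{The limit is nonzero if $r<r_c$.} Suppose that $h\to0$, and let $\varphi(y)=\E[yh/(1+yh)]$. By Mecke's formula, with $h$ independent of $A,B$,
\[
\varphi(y)\ge d\,\E\frac{ywh}{r'+(A+y)(B+wh)}\ge d\,\E\varphi(yw/r')\;\E\frac1{(1+A/y)(1+(A+y)B/r')}.
\]
The last factor tends to one. So $\psi=\liminf\varphi/\varphi(1)$ satisfies $\psi(y)\ge d\,\E\psi(yw/r)$ and $\psi(y)\ge\min(y,1)$. Iteration gives
\[
1\ge d^n\E\min(1,w_1\cdots w_n/r^n).
\]
By Cram\'er's theorem and the minimax theorem, the $n$-th root of the right side tends to $\min_{0\le\alpha\le1}d\,\E(w/r)^\alpha$; this is the criterion of Lyons--Pemantle \cite{LP}. For $r<r_c$ the limit exceeds one, a contradiction.

\paragraph{Tails.} Let $h$ be a nonzero solution of \eqref{eq:RDE}, or let $h=h_{\delta,t}$ with $z\in\mbb K$ and $\delta,t$ small. For any $q'\in(q,1/d)$ there is $a>0$ with $\P(A\le a)\le q'$. In the second case this follows by compactness from the two preceding paragraphs. We have $h\le1/a+1_{A\le a}B/r$. So $\varphi(y)=\E\min(h/y,1)$ satisfies
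\[
\varphi(y)\le Cy^{-\alpha}+dq'\E\varphi(yr/w)\qquad\text{for every }\alpha\in(0,1].
\]
Iterating, we get $\varphi(y)\le Cy^{-\alpha}$ whenever $dq'\E(w/r)^\alpha<1$. This holds for all small $\alpha$, which proves the moment bound.

If $r\ge r_c$, let $\alpha$ attain the minimum defining $r_c$, so that $d\,\E(w/r)^\alpha\le1$. For a nonzero solution the tail bound gives $\E h^\alpha<\infty$; if $\alpha<1$, use it with a slightly larger exponent. But then $\E h^\alpha<\E(B/r)^\alpha\le\E h^\alpha$. So there is no such solution.

Uniqueness for $r<r_c$ is proved in Step 2 of Appendix \ref{app:stability}. All subsequential limits therefore coincide.\qed

\section{Proof of Lemma \ref{lem:stability}}\label{app:stability}
Here $h_*$ is any nonzero solution of \eqref{eq:RDE}; it has the tail bound proved above. Write $\xi\approx\xi'$ if $|\xi-\xi'|\le C\ms C^C\varepsilon^c$ outside an event of that probability. We may assume that this error is small. For laws, write $a\preceq a'$ if $(a-a')_+\approx0$ in some coupling, and $a\sim a'$ if $a\approx a'$ in some coupling.

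All variables below obey a polynomial tail bound as in the lemma. Truncation at a small power of $1/\varepsilon$ shows that $\approx$ is preserved by maps whose local Lipschitz constants grow polynomially. It also shows that $\xi\le\xi'$ together with $\xi'\preceq\xi$ implies $\xi\approx\xi'$.

For scalar variables $a,b\ge0$, let $\Phi(a,b)=B/(r+AB)$ with $B=\sum w_la_l$ and $A=\sum w_lb_l$. This is increasing in $a$ and decreasing in $b$. Call $(a,b)$ a \emph{subsolution} if each variable lies in $[c,C]$ with probability at least $c$, and
\[
a\preceq\Phi(a,b),\qquad\Phi(b,a)\preceq b.
\]

\paragraph{Step 1: subsolutions are solutions.} For independent $a,b,w$, put $\mc E(a,b)=d\,\E[wab/(1+wab)]$. Mecke's formula gives the conservation law
\[
\mc E(\Phi(a,b),b)=\E\frac{AB}{r+AB}=\mc E(a,\Phi(b,a)).
\]
For a subsolution, up to admissible errors, the left side is at least $\mc E(a,b)$ and the right side is at most $\mc E(a,b)$. So both are $\approx\mc E(a,b)$. The functions $y\mapsto\mc E(y,b)$ and $y\mapsto\mc E(a,y)$ have derivative at least $c(1+y)^{-2}$. Hence $a\sim\Phi(a,b)$ and $b\sim\Phi(b,a)$.

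\paragraph{Step 2: scalar rigidity.} Let $(a,b)$ be a subsolution whose laws are within a small fixed distance of that of $h_*$. We show that $a\sim\lambda h_*$ and $b\sim h_*/\lambda$ for some $\lambda$.

For $\lambda\in[1/2,2]$, the pair $(a',b')=(\lambda h_*,h_*/\lambda)$ is an exact solution. Couple $a$ with $a'$, and $b$ with $b'$, by quantiles. By monotonicity, $(a\vee a',b\wedge b')$ is a subsolution, so Step 1 applies to it. Forming all sums with the same weights and coupled summands, we have
\[
\Phi(a\vee a',b\wedge b')\ge\Phi(a,b)\vee\Phi(a',b')\succeq a\vee a'.
\]
Thus the first inequality is an approximate equality.

Restrict to the event that the $A$-sum is empty and the $B$-sum has two terms with weights in $[c,C]$. On this event the gap in that inequality is at least $c\min\{(a_1-a_1')_+,(a_2-a_2')_-\}$. Hence
\[
e_+(\lambda)e_-(\lambda)\approx0,\qquad e_\pm(\lambda):=\E\min\{(a-\lambda h_*)_\pm,1\}.
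\]
We have $e_+(1/2)\ge c$ and $e_-(2)\ge c$. By continuity there is a $\lambda$ with $e_+(\lambda)=e_-(\lambda)$, and then $a\sim\lambda h_*$. By Step 1 the pair $(b,a)$ is also a subsolution, so $b\sim\lambda'h_*$ for some $\lambda'$. For the sums formed from $h_*$, the equation now says that
\[
\frac{B}{r+\lambda\lambda'AB}\sim\frac B{r+AB}.
\]
This forces $\lambda\lambda'\approx1$.

The same argument proves uniqueness in Lemma \ref{lem:tree}. If $a=b$ is any exact nonzero solution, it gives $e_+e_-=0$ for all $\lambda>0$. The disjoint open sets $\{e_+>0\}$ and $\{e_->0\}$ are nonempty, so they do not cover $(0,\infty)$. Thus $a=\lambda h_*$ in law, and $\lambda^2=1$.

\paragraph{Step 3: matrices.} The equation is invariant under $(h,\wt h)\mapsto(ghg,g^{-1}\wt hg^{-1})$ for $g>0$. Put $\chi=(1+\tr h)^{-1}$, computed before this change. Choose $g$ close to $1$ so that afterwards $\E\chi h$ is scalar. Then the traceless part $h^\circ$ satisfies $\E\chi h^\circ=0$.

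We have $B(r+AB)^{-1}=(A+rB^{-1})^{-1}$, by continuity if $B$ is singular. This is operator monotone in each variable, so $(\lambda_{\max}(h),\lambda_{\min}(\wt h))$ is a subsolution. By Step 1, the inequality
\[
\lambda_{\max}(B(r+AB)^{-1})\le\Phi(\lambda_{\max}(h),\lambda_{\min}(\wt h))
\]
is an approximate equality. On the event used in Step 2, this says that
\[
\|w_1h_1^\circ+w_2h_2^\circ\|_2\approx w_1\|h_1^\circ\|_2+w_2\|h_2^\circ\|_2,
\]
and therefore $\|h_1^\circ\|_2\|h_2^\circ\|_2\approx\tr h_1^\circ h_2^\circ$. Multiply by $\chi_1\chi_2$ and take expectations:
\[
(\E\chi\|h^\circ\|_2)^2\approx\|\E\chi h^\circ\|_2^2=0.
\]
So $h^\circ\approx0$. Step 2 now gives $h\sim\lambda h_*1_2$ and $\lambda_{\min}(\wt h)\sim h_*/\lambda$. Applied to the subsolution $(\lambda_{\max}(\wt h),\lambda_{\min}(h))$, it also gives $\lambda_{\max}(\wt h)\sim h_*/\lambda$. Hence $\wt h\sim\lambda^{-1}h_*1_2$. Undoing the change of variables proves the lemma with $Q=\lambda g^{-2}$.\qed

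\section{Proof of Lemma \ref{lem:tree}(b)}\label{app:walk}
We express $\sigma_{\delta,t}$ as the variance of an additive functional of a walk on the tree, and use the standard decomposition of such a functional into a martingale and a corrector.

\paragraph{The walk.} Each vertex has a row copy and a column copy, joined by an edge of weight $-z$. At a row copy, write $h=B/(r+AB)$, where $A=\Lambda+\sum w_lh_l$ runs over the out-children and $B=\wt\Lambda+\sum w_lh_l$ over the in-children. The walk does one of the following.
\begin{itemize}
\item It stops with probability $h\Lambda$, or moves to the column copy of the $A$-child $l$ with probability $hw_lh_l$.
\item With the remaining probability $r/(r+AB)$ it crosses the $z$-edge. It then stops with conditional probability $\wt\Lambda/B$, or moves to the row copy of the $B$-child $l$ with conditional probability $w_lh_l/B$.
\end{itemize}
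At a column copy the roles are reversed. On a tree, $G_{oa}$ is a product along the path from $o$ to $a$. It follows that the walk from $o$ stops at $a$ with probability $\mbf\Lambda_a|G_{oa}|^2/h_o$. By \eqref{eq:ward} these probabilities sum to one.

Let $\mc H$ be the net number of $z$-edges crossed, counting a crossing as $+1$ if it starts from a copy of the same type as $o$, and as $-1$ otherwise. The rotation $z\mapsto ze^{i\theta}$ multiplies $G_{oa}$ by $e^{\pm i\theta\mc H}$, the sign depending on the type of $o$.

Let $\mbf E$ denote expectation over the walk. Let $\Pi$ be its killed transition operator, acting on functions of the subtree and the copy through which it is entered. The probabilities of moving to a child are the $\pi^\pm$ of Appendix \ref{app:tree}. By Mecke's formula and \eqref{eq:stationary}, for $g\ge0$,
\begin{align}
\E[\bar{\ms w}(h)\Pi g]=\E[\ms w(h)g],\qquad\text{and hence}\qquad\sum_{j\ge0}\E[\ms v(h)\Pi^jg]=\E[\bar{\ms w}(h)g].\label{eq:occupation}
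\end{align}
We omit the argument $h$ from now on. Since $\delta\E h\le C\delta^\alpha$, we have $\E\ms v\simeq t$.

Let $\mc P(\theta)$ be the orthogonal projection onto $\{(\wt\Lambda^{1/2}v,\Lambda^{-1/2}(X-ze^{i\theta})v):v\in\mbb C^N\}$. The singular values of $\mc P'(0)$ are the $\sqrt{r\tau_l}$, each taken twice. Up to signs and a constant diagonal matrix, the entries of $\mc P$ are those of $\mbf\Lambda^{1/2}G\mbf\Lambda^{1/2}$. Pass to the tree and apply Mecke's formula to the field at the root. Then $(2N)^{-1}\|\mc P'(0)\|_2^2$ converges to $\E[\ms v\,\mbf E\mc H^2]$. We also compare $\mc P'(0)$ with $(\mc P(\theta)-\mc P(-\theta))/2\theta$, whose norm is at most $1/\theta$. Mirsky's inequality for singular values gives the second of the relations
\begin{align}
r\sigma_{\delta,t}=\E[\ms v\,\mbf E\mc H^2],\qquad\int(\sqrt{r\tau}-1/\theta)_+^2\diff\rho_{\delta,t}\le\E\Bigl[\ms v\,\mbf E\Bigl(\mc H-\frac{\sin\theta\mc H}\theta\Bigr)^2\Bigr].\label{eq:height}
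\end{align}

We will show that $c\le\sigma_{\delta,t}\le C$, and that $t\mc H^2$ is uniformly integrable when the tree is biased by $\ms v/\E\ms v$. The right side of the inequality in \eqref{eq:height} then vanishes as $\theta^2/t\to0$. The choice $\theta^2=\sqrt{st}$ proves the lemma.

\paragraph{Extreme values of $h$.} Call $h$ \emph{regular} if $1/K\le h\le K$. Put $\ms V(h)=\min(h,1)^\alpha$, where $\alpha$ is so small that $dq\E(w/r)^\alpha<1$ on $\mbb K$. Then $\bar{\ms w}\le C\ms V$. We claim that for large $K$ and small $t$ there is $\kappa<1$ such that, for $g\ge0$,
\begin{align}
\E[\ms V\,\Pi g;\text{irregular}]\le\kappa\,\E[\ms Vg;\text{irregular}]+C\E[g;\text{regular}].\label{eq:lyapunov}
\end{align}
By Mecke's formula, we must bound $d\,\E[\ms V(h^\pm)\pi^\pm;h^\pm\text{ irregular}]$ for a child of value $y$. For regular $y$ the bound $d$ suffices. In the remaining cases, $o(1)$ refers to $t\to0$ followed by $K\to\infty$.
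\begin{itemize}
\item Let $y<1/K$. The parent is irregular only if $B\le2r/K$, or on an event of probability $o(1)$. We have $\ms V(h^+)\pi^+\le(wy/r)^\alpha$ and $\ms V(h^-)\pi^-\le(wyB/r)^\alpha$. Since $\E B^{2\alpha}\le C$, the two contributions are at most $(dq\E(w/r)^\alpha+o(1))y^\alpha$ and $o(1)y^\alpha$.
\item Let $y>K$. We have $\pi^+\le r/(r+AwK)$ and $\ms V(h^-)\le\ms V(1/(wK))$. The two contributions are at most $dq+o(1)$ and $o(1)$.
\end{itemize}
This proves \eqref{eq:lyapunov}. Fix $\kappa'\in(1,1/\kappa)$. It follows that every bounded $g\ge0$ with $g\le\kappa'\Pi g+C$ satisfies
\begin{align}
\E\ms Vg\le C+C\E[g;\text{regular}].\label{eq:regular}
\end{align}

Let $\mc L$ be the number of steps of the walk, and $\ms n=\mbf E\mc L=\sum_j\Pi^j1$. By \eqref{eq:occupation}, $\E\ms v\ms n\le C$, so $\E[\ms n;\text{regular}]\le C/t$. Applying \eqref{eq:regular} to the partial sums of $\ms n$, and then \eqref{eq:occupation}, we get
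\begin{align}
\E[\ms v\,\mbf E\mc L^2]\le2\E\bar{\ms w}\ms n\le C/t.\label{eq:life}
\end{align}

\paragraph{The corrector.} Put $\phi=\mbf E\mc H$. Differentiating $G$ in $\theta$ and using \eqref{eq:ward} gives $\mbf E\mc H^2\le r/\delta^2$, so $\phi$ is bounded. Let $\phi^+$ equal $\phi_l$, $-\phi_l$ or $0$, according as the first step goes to a $B$-child $l$, goes to an $A$-child $l$, or stops. Then $|\phi-\mbf E\phi^+|\le1$ and $\mbf E(\phi^+)^4=\Pi\phi^4$. By \eqref{eq:occupation},
\[
\E\bar{\ms w}\bigl[\mbf E(\phi^+)^4-(\mbf E\phi^+)^4\bigr]\le\E\bar{\ms w}\bigl[\phi^4-(\mbf E\phi^+)^4\bigr]\le C\,\E\ms V(1+|\phi|^3).
\]
The bracket on the left is nonnegative. Consider the event $\mc B$ that the root has no leads and exactly one child of each kind, both regular and with weights in $[c,C]$. Label the $B$-child $1$ and the $A$-child $2$. On $\mc B$ we have $\bar{\ms w}\ge c$, and the bracket is at least $c(\phi_1+\phi_2)^4$.

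For i.i.d.\ real variables, Jensen's inequality gives $\|\phi_1\|_{L^4}\le\frac32\|\phi_1+\phi_2\|_{L^4}$. Therefore $\E[\phi^4;\text{regular}]\le C\E\ms V(1+|\phi|^3)$. Apply \eqref{eq:regular} with $g=\phi^4$, and then H\"older's inequality. We obtain $\E\ms V\phi^4\le C$.

\paragraph{Conclusion.} Write $\mc H=\phi+\sum_j\xi_j$ with martingale increments $\xi_j$. Up to sign, the increment $\xi$ from a given state is $1+\phi^+-\phi$ if the $z$-edge is crossed, and $\phi^+-\phi$ otherwise. By \eqref{eq:occupation},
\[
\E[\bar{\ms w}\,\mbf E\xi^4]\le C,\qquad r\sigma_{\delta,t}=\E\ms v\phi^2+\E[\bar{\ms w}\,\mbf E\xi^2]\le C.
\]

For the lower bound, the event $\mc B$ gives
\[
\E[(1+\phi_1-\phi)^2+(\phi_2+\phi)^2;\mc B]\le C\sigma_{\delta,t}.
\]
Hence $\E[(1+\phi_1+\phi_2)^2;\mc B]\le C\sigma_{\delta,t}$. By independence, $\E[(\phi+\frac12)^2;\text{regular}]\le C_K\sigma_{\delta,t}$, and this holds for every large $K$. On $\mc B$ the root is regular for some larger $K$. The identity
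\[
1=(1+\phi_1-\phi)-(\phi_1+\tfrac12)+(\phi+\tfrac12)
\]
now gives $\sigma_{\delta,t}\ge c$.

Finally, split $\sum\xi_j$ according to whether $\mbf E\xi^4\le y$ at the current state. Under the biased law, the first part has fourth moment at most $Cy/t^2$, by the martingale Rosenthal inequality and \eqref{eq:life}. The second part has second moment at most $C/(t\sqrt y)$, by \eqref{eq:occupation}. The term $\phi$ has fourth moment at most $C/t$. Since $y$ is arbitrary, $t\mc H^2$ is uniformly integrable.\qed

\end{document}
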